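# Complementation, union and separation of unambiguous automata need exponentially many states

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that complementing an n-state unambiguous finite automaton (UFA) can require a UFA with 2^{Ω(n)} states. The same holds for the union of two UFAs, and for separating two disjoint NFAs by a UFA. All three bounds are optimal up to the constant in the exponent; the previous lower bounds were quasipolynomial. We also show that the complement of a UFA can require 2^{Ω(√n)} states even as an NFA. Over the binary alphabet we lose only logarithmic factors in the exponents.

## 1. Introduction

A nondeterministic finite automaton (NFA) is *unambiguous* if every word has at most one accepting run. Drabik, Dürr, Frei, Mazowiecki and Węgrzycki [1] determined the fine-grained complexity of recognising such automata. As they recall, complementation and union are known to be superpolynomial for UFAs. We determine the true cost of these operations.

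**Previous results.** Colcombet [2] conjectured that UFAs can be complemented with polynomial blowup, and that disjoint NFAs have polynomial-size UFA separators. Raskin [3] refuted the first conjecture. Göös, Kiefer and Yuan [4] proved lower bounds of $n^{\tilde\Omega(\log n)}$ for complementation (using [5]) and for union, and of $n^{\Omega(\log n)}$ for separation. Pabbaraju's optimal bound for Clique versus Independent Set [6] improves the complementation bound to $n^{\Omega(\log n)}$ over large alphabets. By Yannakakis' protocol [7], cutting the input at one fixed position cannot give more than $n^{O(\log n)}$.

The best upper bound for complementation is $\sqrt{n+1}\,2^{n/2}$, due to Indzhev and Kiefer [9], who improved on [8]. It gives $\mathrm{poly}(n)\,2^{n/2}$ for union. Determinisation gives $2^n$ for separation. Closing the gap for complementation is described in [4] as one of the foremost challenges in the area.

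**New results.** The following hold for all large $n$, over finite alphabets depending on $n$.

**Theorem 1 (complement).** There is an $n$-state UFA such that every UFA for the complement of its language has $2^{\Omega(n)}$ states.

**Theorem 2 (union).** There are two $n$-state UFAs such that every UFA for the union of their languages has $2^{\Omega(n)}$ states.

**Theorem 3 (separation).** There are $n$-state NFAs with disjoint languages $L_0,L_1$ such that every UFA accepting all of $L_0$ and none of $L_1$ has $2^{\Omega(n)}$ states.

**Theorem 4 (nondeterministic complement).** There is an $n$-state UFA such that every NFA for the complement of its language has $2^{\Omega(\sqrt n)}$ states.

**Theorem 5 (binary alphabet).** Over $\{0,1\}$, Theorems 1 and 2 hold with the bound $2^{\Omega(n/\log^2 n)}$, Theorem 3 with $2^{\Omega(n/\log n)}$, and Theorem 4 with $2^{\Omega(\sqrt{n/\log n})}$.

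So the first three problems have state complexity $2^{\Theta(n)}$. We do not know whether Theorem 4 is tight. The quasipolynomial separation bound of [4] also holds for complementary languages, a case that Theorem 3 does not cover.

**Method.** Our input words update many three-valued registers in parallel. The proof of Theorem 1 has three parts.

1. An automaton with $s$ states can effectively monitor only $2\log s$ registers at any moment (Section 3).
2. In a recursive tournament of depth $O(\ell)$, each accepting run monitors one register at a time. Any unambiguous way of rejecting must at some moment monitor $\ell$ registers (Sections 4 and 5). That moment depends on the rejecting automaton, so Yannakakis' bound does not apply.
3. The tournament has exponential length, but it folds into a UFA with $O(\ell)$ states (Section 6).

The proofs are self-contained, but several ideas are borrowed. The graph view of unambiguity comes from [7, 9]. Nonnegative juntas and signed dual witnesses come from communication lifting [4, 10], and recursive composition from [11]. The action of a group of relations on the fixed points of its idempotent is classical [12]. The aim of multiplying the cost with each constant number of new states was suggested by the recent bound for two-way automata [13].

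## 2. Programs

Logarithms are binary, and $[k]=\{1,\dots,k\}$. Graphs are finite and simple, and $\sim$ denotes adjacency. We view $S_3$ as the permutation group of $\mathbb Z_3$ and identify $\mathbb Z_3$ with its subgroup of translations. Groups and relations act on the right.

Let $K,K'$ be graphs. Two distinct pairs $(u,u'),(v,v')\in V(K)\times V(K')$ *conflict* if $u\not\sim v$ (which includes $u=v$), while $u'=v'$ or $u'\sim v'$. A relation is *safe* if no two of its pairs conflict.

A *program of height $k$* consists of:

- graphs $K_0,\dots,K_T$, called *layers*;
- an action of $S_3^k$ on each layer by automorphisms, trivial on $K_0$ and $K_T$;
- relations $R_t\subseteq V(K_{t-1})\times V(K_t)$ for $t\in[T]$, called *steps*.

It is *safe* if all its steps are safe. An *input* is $x=(x_0,\dots,x_T)$ with $x_t\in\mathbb Z_3^k$. A *run* on $x$ is a sequence $v_0,\dots,v_T$ with $(v_{t-1}x_{t-1},v_t)\in R_t$ for all $t$. The height can always be increased by adding factors that act trivially.

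A *subcube* is a set of inputs obtained by fixing some coordinates $x_{t,i}$. Its *load* is the maximum, over $t$, of the number of fixed coordinates of $x_t$.

A graph $H$ *hosts* the program if every layer embeds in $H$ as an induced subgraph. Fix such embeddings, a vertex of $K_0$ and a vertex of $K_T$. We obtain an automaton with state set $V(H)$, whose initial and final states are these two vertices. Its alphabet $\Sigma$ has:

- a letter $\mathsf r_t$ acting as $R_t$, for each step;
- a letter $\mathsf a_{t,g}$ acting as $g$ on the copy of $K_t$, for each $t$ and $g\in S_3^k$.

There are no other transitions. An *encoding* of $x$ is a word $u_0\mathsf r_1u_1\cdots\mathsf r_Tu_T$, where each $u_t$ has the form $\mathsf a_{t,g_1}\cdots\mathsf a_{t,g_j}$ with $g_1\cdots g_j=x_t$. The automaton accepts an encoding of $x$ exactly when the program has a run on $x$ between the two chosen vertices.

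**Lemma 1.** If the program is safe, the automaton is unambiguous on all of $\Sigma^*$.

*Proof.* Every letter is a safe relation on $H$. Given two distinct accepting runs on one word, consider the last position at which their transitions differ. The targets coincide, so the sources are adjacent. By safety the two states are adjacent at all earlier times. But the runs start in the same state. ∎

## 3. From automata to subcubes

**Lemma 2.** A subgroup $\Lambda\le S_3^k$ of index at most $s$ contains the translation subgroup of the $i$-th factor for all but at most $2\log s$ indices $i$.

*Proof.* Let $\Lambda_i$ consist of the elements of $\Lambda$ supported on $\{1,\dots,i\}$, and let $A_i$ be its projection to factor $i$. Then $|\Lambda_i|=|\Lambda_{i-1}||A_i|$, so $\prod_i[S_3:A_i]\le s$. Hence $A_i=S_3$ for all but at most $\log s$ indices. The same holds for supports in $\{i,\dots,k\}$.

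Suppose $i$ is good in both senses, and let $\sigma,\tau\in S_3$. Choose elements of $\Lambda$ supported on $\{1,\dots,i\}$ and on $\{i,\dots,k\}$, with $i$-th components $\sigma$ and $\tau$. Their commutator is $[\sigma,\tau]$ in factor $i$ and trivial elsewhere. The commutators of $S_3$ generate the translations. ∎

For an NFA $U$, let $\rho(w)_{zz'}$ be the number of paths from $z$ to $z'$ labelled $w$. If $U$ is unambiguous and *trim*, meaning that every state lies on an accepting run, all these numbers are 0 or 1.

**Lemma 3.** Fix a program, and let $U$ be an NFA with $s$ states whose alphabet contains $\Sigma$. For each input $x$ there are a finitely supported probability distribution $\pi_x$ on its encodings and a matrix $\Phi(x)$ such that, for all states $z,z'$:

1. $\Pr_{w\sim\pi_x}[\rho(w)_{zz'}>0]\le\Phi(x)_{zz'}\le\mathbb E_{w\sim\pi_x}\rho(w)_{zz'}$;
2. the function $x\mapsto\Phi(x)_{zz'}$ is a nonnegative combination of indicators of subcubes of load at most $2\log s$.

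*Proof.* Fix $t$. Map each word over the letters $\mathsf a_{t,g}$ to the pair consisting of its reachability relation in $U$ and its product in $S_3^k$. These pairs form a finite monoid, with a projection $\theta$ onto $S_3^k$.

Let $\Gamma$ be a smallest subsemigroup that projects onto $S_3^k$. For $\gamma\in\Gamma$, the subsemigroups $\gamma\Gamma$ and $\Gamma\gamma$ also project onto $S_3^k$, so both equal $\Gamma$. Thus $\Gamma$ is a group. Let $e$ be its identity, and choose a word $u_\gamma$ representing each $\gamma\in\Gamma$.

Write $p\gamma$ for the set of states reachable from $p$ by $\gamma$. Call $p$ *recurrent* if $p\in pe$. We need two facts.

(a) *If $z'\in z\gamma$, there is a recurrent $p\in ze$ with $z'\in p\gamma$.* Indeed $\gamma=e^{s+1}\gamma$, and a path through this product repeats a state at the ends of two of the factors $e$.

(b) *If $p$ is recurrent, the orbit of the set $pe$ under $\Gamma$ has at most $s$ elements.* Since $p\in p\gamma\gamma^{-1}$, there is $q\in p\gamma$ with $p\in q\gamma^{-1}$. Then $qe\subseteq p\gamma\subseteq q\gamma^{-1}\gamma=qe$. So $(pe)\gamma=p\gamma$ is one of the $s$ sets $qe$.

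Let $m_\gamma(z,z')$ count the recurrent $p\in ze$ with $z'\in p\gamma$. By (a), the integer matrix $m_\gamma$ has the same support as $\rho(u_eu_\gamma)$. It is also entrywise at most $\rho(u_eu_\gamma)$. Let $h_t(g)$ be the average of $m_\gamma$ over all $\gamma\in\Gamma$ with $\theta(\gamma)=g$.

Each entry of $h_t$ is a sum of functions
$$g\longmapsto\Pr_{\gamma\in\Gamma}[\,z'\in p\gamma\mid\theta(\gamma)=g\,],\qquad p\text{ recurrent}.$$
Let $\Gamma_p$ be the stabiliser of $pe$. For $\delta\in\Gamma_p$ we have $p\delta\gamma=p\gamma$. So this function is invariant under left multiplication by $\theta(\Gamma_p)$, which has index at most $s$ by (b). By Lemma 2, its restriction to $\mathbb Z_3^k$ depends on at most $2\log s$ coordinates.

Now put
$$\Phi(x)=h_0(x_0)\,\rho(\mathsf r_1)\,h_1(x_1)\cdots\rho(\mathsf r_T)\,h_T(x_T).$$
Expanding the product gives property 2. To define $\pi_x$, choose independently for each $t$ a uniform $\gamma$ in that layer's group with $\theta(\gamma)=x_t$, and take $u_t=u_eu_\gamma$. Property 1 follows from the comparison of $m_\gamma$ with $\rho(u_eu_\gamma)$. ∎

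Let $F_U(x)$ be the sum of $\Phi(x)_{zz'}$ over initial $z$ and final $z'$. If $U$ rejects all encodings of $x$, then $F_U(x)=0$. If $U$ accepts all of them, then $F_U(x)\ge1$, with equality when $U$ is unambiguous.

## 4. Tournaments

A *gadget* is a program whose vertices are coloured 0 or 1, such that:

- steps and actions preserve colours;
- the first layer consists of two nonadjacent vertices, one of each colour;
- the last layer consists of two adjacent vertices, one of each colour.

Let $P_c$ be the set of inputs that have a run of colour $c$. An input outside $P_0\cup P_1$ is a *tie*. A subcube *blocks* $c$ if it is disjoint from $P_c$. A gadget is *cross-safe* if no step contains two conflicting pairs of different colours.

Write $G^\circ$ for $G$ with its colours exchanged. Let $\mathrm{Id}$ be the one-step gadget in which both colours always have a run. It is not cross-safe.

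A *tournament* has a finite set of *players*, each coloured 0 or 1, and a sequence of *rounds*. A round specifies a set of *watchers*, each with a *test value* in $\mathbb Z_3$, and a sequence of *duels*. A duel is a triple $(u_0,u_1,G)$, where $G$ is a gadget and $u_0\ne u_1$ are players not watching this round. Player $u_c$ plays *side* $c$.

Two players become *separated* at the end of a duel between them, or at the end of a round that both watch with different test values. We require that every two players are eventually separated.

Give all gadgets in the duels the same height $k$. The tournament then defines a gadget of height $k+1$, as follows. Vertices belonging to a player have that player's colour, and vertices not mentioned in a step stay put.

1. Before and after each round, the layer has one vertex per player. Two players are adjacent if they are already separated. The first step sends the initial vertex of colour $c$ to all players of colour $c$.
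2. A round opens by replacing each watcher $u$ with vertices $(u,z)$, $z\in\mathbb Z_3$, and sending $u$ to $(u,0)$. These vertices inherit the adjacencies of $u$. In addition, $(u,z)\sim(v,z')$ whenever $z\ne z'$, for all watchers $u,v$. In every layer of the round, factor $k+1$ acts on the *registers* $z$.
3. A duel $(u_0,u_1,G)$ starts with a step sending $u_c$ to the first vertex of colour $c$ in a copy of $G$. The layers, actions and steps of $G$ follow. One more step sends the last vertex of colour $c$ back to $u_c$. Throughout, a vertex of colour $c$ in $G$ belongs to $u_c$ and has the adjacencies of $u_c$ to all vertices outside the copy.
4. A round closes by sending $(u,z)$ to $u$ if $z$ is the test value of $u$, and nowhere otherwise.
5. The last step sends every player to the final vertex of its colour.

The actions are colour-preserving automorphisms, as required.

**Lemma 4.** The tournament is safe if the gadgets of all its duels are safe. It is cross-safe if the gadgets of all duels between players of different colours are cross-safe.

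*Proof.* The targets of the first step are distinct and nonadjacent. The sources of the last step are distinct and pairwise adjacent. Opening a round, and entering or leaving a duel, are injective and create no edge. Closing a round is injective, and newly separated watchers come from vertices with different registers, which were adjacent.

During a duel, adjacencies involving a vertex outside the copy of $G$ do not change, because $G$ preserves its colours. So any conflict is a conflict within $G$, and both claims follow. ∎

For an input $x$, let $x_e$ be the input it gives to duel $e$. For a round $r$, let $D_r$ be the sum of $x_{t,k+1}$ over the layers $t$ of that round. A player *passes its tests* if $D_r$ equals its test value in every round $r$ that it watches. Then $x\in P_c$ exactly when some player of colour $c$ passes its tests and its side has a run on $x_e$ in each of its duels $e$.

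For a subcube $C$, let $C_e$ be its projection to the inputs of $e$, and let $B$ be its image under $D=(D_r)_r$. The set $B$ is a subcube. It fixes $D_r$ exactly when $C$ fixes coordinate $k+1$ in every layer of round $r$. The $x_e$ and $D$ depend on disjoint sets of coordinates. This gives two facts.

**(F1)** $\mathrm{load}(C)\ge\mathrm{load}(C_e)$. If $B$ fixes the round containing $e$, then $\mathrm{load}(C)\ge\mathrm{load}(C_e)+1$.

**(F2)** Suppose $C$ blocks $c$, and a player of colour $c$ passes its tests at some point of $B$. Then $C_e$ blocks that player's side in one of its duels $e$.

We use three tournaments. In each, all pairs of players are separated.

**The base $G_0$.** There are two players, of colours 0 and 1, and one round without duels. Both players watch, with test values 1 and 2 respectively.

**$\mathrm{Tri}(G)$.** There are three rounds and fourteen players.

- For $c\in\{0,1\}$ and $i\in[3]$, player $(c,i)$ has colour $c$. It watches only round $i$, with test value 0.
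- Each $\sigma\in\{1,2\}^3$ is a player, whose colour is the parity of the number of 2s in $\sigma$. It watches every round $r$, with test value $\sigma_r$.

In each round, every two of the four non-watchers duel using $G$. The order and the sides are arbitrary.

**$\mathrm{Quad}(G,G')$.** Players $a_1,a_3$ have colour 0, and players $b,b'$ have colour 1.

| Round | Watchers (test value) | Duels |
|---|---|---|
| 1 | $a_1$ (0), $b'$ (1) | $(a_3,b,G)$ |
| 2 | none | $(a_1,a_3,G')$, $(b,b',G')$ |
| 3 | $a_3$ (0), $b'$ (1) | $(a_1,b,G)$ |

Define
$$G_{\ell+1}=\mathrm{Quad}\big(\mathrm{Quad}(G_\ell,\mathrm{Tri}(G_\ell))^\circ,\ \mathrm{Tri}(G_\ell)\big),$$
$$W_0=G_0,\qquad W_{\ell+1}=\mathrm{Quad}(W_\ell,\mathrm{Id}).$$
By Lemma 4, every $G_\ell$ is safe and every $W_\ell$ is cross-safe. In $G_\ell$, Tri raises the hardness, and Quad transfers that hardness to a gadget with a small host.

## 5. Witnesses

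For a real function $\mu$ on inputs, write $\mu(C)=\sum_{x\in C}\mu(x)$. An *$(\ell_0,\ell_1)$-witness* for a gadget is such a function, of total sum 1, with the following property:

> If a subcube $C$ blocks $c$ and $\mu(C)\ne0$, then $\mathrm{load}(C)\ge\ell_c$.

Negative values are allowed. When the height is increased, we extend $\mu$ by requiring the new coordinates to be 0, and it remains a witness.

For a tournament with three rounds, take a function $\psi:\mathbb Z_3^3\to\mathbb R$ of sum 1 and a witness $\mu_e$ for each duel. Let $\mu(x)$ be proportional to
$$\psi(D)\prod_e\mu_e(x_e)$$
when coordinates $1,\dots,k$ vanish in all layers outside the duels, and let it be 0 otherwise. Normalise its sum to 1.

On any subcube, all nonempty fibres of the linear map $D$ have the same size. Hence $\mu(C)$ is a multiple of $\psi(B)\prod_e\mu_e(C_e)$, and we obtain:

**(F3)** If $\mu(C)\ne0$, then $\psi(B)\ne0$ and $\mu_e(C_e)\ne0$ for every $e$.

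**Lemma 5.** If $G$ has an $(\ell,\ell)$-witness supported on ties, then $\mathrm{Tri}(G)$ has an $(\ell+1,\ell+1)$-witness supported on ties.

*Proof.* Let $\phi(0)=-2$ and $\phi(1)=\phi(2)=1$. Put
$$\psi(D)=\tfrac18\big(\mathbf 1[D\in\{1,2\}^3]-\phi(D_1)\phi(D_2)\phi(D_3)\big).$$
This function has sum 1 and vanishes on $\{1,2\}^3$. On the support of $\mu$, every player $\sigma$ therefore fails a test, and every other player takes part in a tied duel. So $\mu$ is supported on ties.

Let $C$ block $c$, with $\mu(C)\ne0$. The players $\sigma$ have no duels, so by (F2) the set $B$ contains no $\sigma$ of colour $c$.

Suppose $B$ has a free coordinate. Exchanging 1 and 2 in that coordinate changes the colour, so $B$ misses $\{1,2\}^3$ altogether. Since $\phi$ sums to zero, $\psi(B)=0$, contradicting (F3).

So $B$ is a single point in the support of $\psi$, and some $D_i$ is 0 there. By (F2), player $(c,i)$ is blocked in some duel $e$. By (F3), $\mathrm{load}(C_e)\ge\ell$. All rounds are fixed, so (F1) gives $\mathrm{load}(C)\ge\ell+1$. ∎

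**Lemma 6.** Suppose $G$ has an $(\ell_0,\ell_1)$-witness and $G'$ has an $(\ell',\ell')$-witness, where $\ell'\ge\max(\ell_0,\ell_1+1)$. Then $\mathrm{Quad}(G,G')$ has an $(\ell_0,\ell_1+1)$-witness $\mu$. Moreover:

- if the witness of $G'$ is supported on ties, so is $\mu$;
- if $G'=\mathrm{Id}$ and the witness of $G$ is supported on $P_0$, so is $\mu$.

*Proof.* Let $\psi$ equal $1$ at $(0,0,1)$ and $(1,0,0)$, equal $-1$ at $(0,0,0)$, and vanish elsewhere. Every player duels in round 2. On the support of $\psi$, either $a_1$ or $a_3$ passes its test. These observations give the two support claims.

Let $\mu(C)\ne0$. We use (F1)–(F3). If $C$ blocks 0, then $a_1$ or $a_3$ is blocked in a duel, since $B$ meets the support of $\psi$. Thus $\mathrm{load}(C)\ge\ell_0$.

Suppose $C$ blocks 1. If $b$ or $b'$ is blocked in round 2, then $\mathrm{load}(C)\ge\ell'$ and we are done. Otherwise $b'$ passes its tests nowhere in $B$, so $B$ has no point with $D_1=D_3=1$. On $B$ we then have
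$$\psi(D)=-\phi(D_1)\,\mathbf 1[D_2=0]\,\phi(D_3),\qquad\text{where }(\phi(0),\phi(1),\phi(2))=(-1,1,0).$$
Since $\psi(B)\ne0$, both $D_1$ and $D_3$ are fixed in $B$. Player $b$ is blocked in round 1 or round 3, so $\mathrm{load}(C)\ge\ell_1+1$. ∎

Every point mass is a $(0,0)$-witness. For Id it is an $(\ell',\ell')$-witness for every $\ell'$, because no subcube blocks a colour of Id. The gadget $G_0$ has a tie and also an input in $P_0$. Induction now gives the following.

**Corollary 7.** $G_\ell$ has an $(\ell,\ell)$-witness supported on ties. $W_\ell$ has a $(0,\ell)$-witness supported on $P_0$.

## 6. A host of linear size

A *stack of depth $h$* is a graph partitioned into *frames* $F_1,\dots,F_h$, each with at most 54 vertices. Some frames other than the last are *marked*, and each vertex $v$ has a bit $\chi(v)$. We require the following for every $u\in F_i$.

- If $F_i$ is unmarked, then $u$ is adjacent to all or none of the vertices in later frames.
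- If $F_i$ is marked, let $F_j$ be the next marked frame, or let $j=h$ if there is none. The adjacency of $u$ to $v\in F_{i+1}\cup\dots\cup F_j$ depends only on $\chi(v)$. Also, $u$ is adjacent to all or none of the vertices in frames after $F_j$.

**Lemma 8.** Every layer of $G_\ell$ is a stack of depth at most $2\ell+1$. Every layer of $W_\ell$ is a stack of depth at most $\ell+1$ without marked frames.

*Proof.* We use induction with an additional invariant. On the frames up to and including the first marked one (all frames, if none is marked), $\chi$ is the colour. All vertices in later frames have one common colour. Exchanging colours preserves this invariant if we flip $\chi$ on those initial frames.

Each layer of $G_0$ is a single frame. Consider $\mathrm{Quad}(G,\mathrm{Tri}(G_\ell))$. Its *calls* are the copies of $G$ in rounds 1 and 3, and the copies of $G_\ell$ inside Tri.

A layer outside the calls is made a single frame. For a layer inside a call, take the stack of the called gadget and put all other vertices into a new first frame, with $\chi$ equal to their colour. There are $4+14$ players, so these frames have at most 54 vertices.

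For a call in round 1, neither watcher is yet separated from either duellist. For a call in round 3, both watchers are separated from both duellists. In both cases the call keeps its colours. We leave the new frame unmarked, and all conditions hold.

For a call inside Tri, we mark the new frame. The adjacency of one of its vertices to a vertex of the call depends only on the latter's colour within the call. The invariant for the call therefore gives the condition on marked frames. Round 2 pairs players of equal colour, so all vertices of the call receive the same colour in Quad. This restores the invariant.

Each application of Quad adds at most one frame. The argument for $W_\ell$ is the same, with calls only in rounds 1 and 3. ∎

**Lemma 9.** Some graph with $O(h)$ vertices contains every stack of depth at most $h$ as an induced subgraph.

*Proof.* Let $\mathcal I$ be a set of integer pairs $(p,q)$ with $0\le p<q\le M$. We define a graph $H(M,\mathcal I)$. Its vertices are triples $(p,q,\tau)$, where $0\le p\le M$, and either $(p,q)\in\mathcal I$ or $q=\infty$. The *type* $\tau$ consists of a name in $[54]$, a subset of $[54]$, and four bits $\chi,\alpha_0,\alpha_1,\alpha_*$.

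For distinct vertices $(p,q,\tau)$ and $(p',q',\tau')$ with $p\le p'$, adjacency is defined as follows.

- If $p=p'$, they are adjacent when each name belongs to the other's subset.
- If $p<p'\le q$, they are adjacent when $\alpha_{\chi'}=1$.
- If $q<p'$, they are adjacent when $\alpha_*=1$.

This graph has $O(M+|\mathcal I|)$ vertices.

A stack embeds in it provided its frames have positions $0\le p_1<p_2<\dots\le M$ with $(p_i,p_j)\in\mathcal I$ for consecutive marked frames $F_i,F_j$. Indeed, give the vertices of such an $F_i$ the value $q=p_j$, and give all other vertices $q=\infty$. The types record the bits $\chi$ and the adjacencies.

It remains to choose the positions. Split the frames into blocks, starting a block at $F_1$ and at each marked frame. Let the blocks have lengths $n_1,n_2,\dots$, and put
$$\lambda_i=\max_j 2^{\lceil\log n_j\rceil-|i-j|}.$$
Then $\lambda_i\ge n_i$ is a power of two, $\lambda_{i+1}\le2\lambda_i$, and $\sum_i\lambda_i\le 3\sum_j2n_j\le6h$.

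Let $s_1=0$, and let $s_{i+1}$ be the least multiple of $\lambda_{i+1}$ that is at least $s_i+\lambda_i$. Since $\lambda_i$ divides $s_i$, we have $s_{i+1}-s_i\in\{\lambda_i,2\lambda_i\}$. Place block $i$ at consecutive positions starting from $s_i$.

We may thus take $M=12h$, and let $\mathcal I$ consist of the pairs $(a2^j,(a+c)2^j)$ in range, with integers $a,j\ge0$ and $c\in\{1,2\}$. There are at most $\sum_j2M/2^j\le4M$ such pairs. ∎

## 7. Proofs of Theorems 1–3

### Complement

By Lemmas 1, 8 and 9, the gadget $G_\ell$ gives a UFA with $O(\ell)$ states. Take its first and last vertices of colour 0 as the initial and final states, and let $L$ be its language.

**Lemma 10.** Let $U$ be a trim UFA with fewer than $2^{\ell/2}$ states, over an alphabet containing $\Sigma$. There is a matrix $N$ such that:

1. $N$ is a real combination, with coefficients summing to 1, of matrices $\rho(w)$ with $w\in\Sigma^*\setminus L$;
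2. if $N_{zz'}\ne0$, then some word of $L$ labels a path from $z$ to $z'$.

*Proof.* Let $\mu$ be the witness for $G_\ell$ from Corollary 7, and put $N=\sum_x\mu(x)\Phi(x)$. Path counts in $U$ are 0 or 1, so Lemma 3 gives $\Phi(x)=\mathbb E_{w\sim\pi_x}\rho(w)$. Since $\mu$ is supported on ties, property 1 follows.

Suppose no word of $L$ leads from $z$ to $z'$. Then $\Phi(\cdot)_{zz'}$ vanishes on $P_0$. So every subcube with a positive coefficient in it blocks 0. These subcubes have load less than $\ell$, so $\mu$ sums to zero on each of them. Thus $N_{zz'}=0$. ∎

Suppose such a $U$ recognised $\Sigma^*\setminus L$. Consider the entries of $N$ from initial states to final states. They sum to 1 by property 1, and they all vanish by property 2. This is impossible, so every UFA for the complement has at least $2^{\ell/2}$ states. Taking $\ell=\Theta(n)$ proves Theorem 1. ∎

### Union

Add letters $\#_0,\#_1,\#_2$. A *block with tag $i\in\{1,2\}$* is a word $\#_iw\#_0$ with $w\in\Sigma^*$. It is *bad* if $w\notin L$. Let $L^{(i)}$ consist of all sequences of blocks with no bad block of tag $i$.

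Each $L^{(i)}$ has a UFA with $O(\ell)$ states. It runs the UFA for $L$ on blocks of tag $i$ and skips the other blocks.

Suppose a trim UFA $U$ with fewer than $2^{\ell/2}$ states recognises $L^{(1)}\cup L^{(2)}$. Let $\alpha,\beta$ be the indicator vectors of its initial and final states. Take $N$ from Lemma 10, and put $N_i=\rho(\#_i)N\rho(\#_0)$.

The set $\mathcal M=\rho(L^{(1)}\cap L^{(2)})$ is a finite monoid of nonzero 0/1 matrices. Choose an idempotent $e\in\mathcal M$ of least rank. It is the only idempotent of $\Gamma=e\mathcal Me$, so $\Gamma$ is a group.

Let $Z=\{p:e_{pp}=1\}$. Let $X$ consist of the columns of $e$ indexed by $Z$, and $Y$ of its rows indexed by $Z$. Then
$$XY=e,\qquad YX=I.$$
For the first identity, $XY\le e^2=e$ entrywise, and the argument for fact (a) in Lemma 3 gives the reverse inequality. For the second, $YX$ is the restriction of $e$ to $Z\times Z$. If $e_{pq}=1$ for distinct $p,q\in Z$, then $(e^2)_{pq}\ge2$, which is impossible.

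Thus $\gamma\mapsto Y\gamma X$ represents $\Gamma$ by nonnegative integer matrices with nonnegative integer inverses. These are permutation matrices. For each orbit $O\subseteq Z$, let $J_O$ have entries $1/|O|$ on $O\times O$ and 0 elsewhere. The average of the elements of $\Gamma$ is
$$E=X\Big(\sum_OJ_O\Big)Y.$$

Suppose $(YN_iX)_{pq}\ne0$. By property 2 of $N$, there is $w\in L$ with $(Y\rho(\#_iw\#_0)X)_{pq}>0$. Since $e\rho(\#_iw\#_0)e\in\Gamma$, the states $p,q$ lie in the same orbit. Consequently $J_O(YN_iX)J_{O'}=0$ for $O\ne O'$. Also $J_O(YN_iX)J_O=\xi_i(O)J_O$ for some real number $\xi_i(O)$.

Put $\lambda_O=\alpha^{\mathsf T}XJ_OY\beta\ge0$. For all $j\ge0$ and all tags $i_1,\dots,i_j$,
$$\sum_O\lambda_O\,\xi_{i_1}(O)\cdots\xi_{i_j}(O)=\alpha^{\mathsf T}EN_{i_1}E\cdots N_{i_j}E\beta.$$
By property 1 of $N$, the right side is a combination, with coefficients summing to 1, of acceptance values of words whose bad blocks have exactly the tags $i_1,\dots,i_j$. It is therefore 0 if both tags occur, and 1 otherwise. Hence
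$$\sum_O\lambda_O\big(1-\xi_1(O)-\xi_2(O)\big)^2=1+1+1-2-2+0=-1.$$
The left side is nonnegative. This contradiction proves Theorem 2. ∎

### Separation

From now on, delete all edges of $W_\ell$ that join vertices of the same colour. It remains a cross-safe gadget with the same runs.

Let $H$ be the host of the original $W_\ell$ given by Lemmas 8 and 9. The new version is hosted, with colours preserved, by the graph $H'$ on $V(H)\times\{0,1\}$ in which $(v,c)\sim(v',c')$ exactly when $v\sim v'$ and $c\ne c'$.

The first and last vertices of colour $c$ define an NFA with $O(\ell)$ states and language $L_c$. The two languages are disjoint. Indeed, accepting runs of colours 0 and 1 on one word would end in adjacent states. Cross-safety would propagate adjacency back to the initial states, which are nonadjacent.

Let $U$ be an $s$-state UFA accepting all of $L_0$ and none of $L_1$. Then $F_U=1$ on $P_0$ and $F_U=0$ on $P_1$. So every subcube with a positive coefficient in $F_U$ blocks 1. The witness $\mu$ for $W_\ell$ from Corollary 7 satisfies $\sum_x\mu(x)F_U(x)=1$. Hence one of these subcubes has $\mu(C)\ne0$, and $2\log s\ge\ell$. This proves Theorem 3. ∎

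## 8. Proof of Theorem 4

An NFA gives only a cover by subcubes, so we need a single hard input in place of a signed witness.

**Lemma 11.** Let $i,j\ge0$ and $1\le i+j\le\ell+1$. There is an input $x$ of $W_\ell$ such that:

- every subcube containing $x$ has load at least $i$ if it blocks 0, and at least $j$ if it blocks 1;
- $x\notin P_1$ if $i\ge1$, and $x\notin P_0$ if $j\ge1$.

*Proof.* The sets $P_0,P_1$ are disjoint, and both are nonempty by induction on $\ell$. If $j=0$, take $x\in P_0$. If $i=0$, take $x\in P_1$.

Otherwise use induction. Choose $D_1=1$ and $D_3=0$. Give the duel of round 1 the input for $(i-1,j)$, and the duel of round 3 the input for $(i,j-1)$. Then $a_1$ and $b'$ fail tests, $a_3$ fails in round 1, and $b$ fails in round 3. So $x$ is a tie.

Let $C\ni x$ block 0. Player $a_3$ must be blocked in round 1. If $B$ fixes $D_1$, the load is at least $(i-1)+1$. Otherwise $a_1$ passes its test somewhere in $B$. It must then be blocked in round 3, which again gives load at least $i$.

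Let $C\ni x$ block 1. Player $b'$ cannot be blocked in a duel, so $B$ fixes $D_3$. Player $b$ is blocked in round 1 or round 3, giving load at least $j$ or $(j-1)+1$ respectively. ∎

Fix $m\ge1$. Let $W=W_{2m}$, which has height $2m+1$, and let $x$ be its input for $(m,m)$.

**Making $W$ safe.** In the steps of $W$, every vertex has at most one predecessor, except in the last step of a copy of Quad. That step merges $a_3$ with $a_1$, and $b'$ with $b$. The two vertices of each merged pair have the same neighbours in their layer.

Form a program $\widehat W$ by replacing every vertex $v$ with copies $(v,j)$, $j\in[2m]$. Two copies are adjacent exactly when their originals are. Actions and non-merging steps operate on the first component. These steps are safe, because their targets are distinct and adjacent targets have different colours.

Before a merging step, we *absorb* $a_3$ into $a_1$ and $b'$ into $b$. We then perform the step with $a_3$ and $b'$ discarded.

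To absorb $u$ into $v$, insert for each $i\in[2m]$ a *selection layer*, followed by a copy of the current layer with trivial action. In the selection layer, each $(v,j)$ is replaced by six vertices
$$(v,j,\epsilon,z),\qquad\epsilon\in\{0,1\},\ z\in\mathbb Z_3.$$
They inherit its adjacencies, and two of the six are adjacent when their values of $z$ differ. Factor $j$ acts on these values $z$, and nothing else moves.

The entering step sends $(v,j)$ to $(v,j,0,0)$ and keeps all other vertices. It also sends $(u,i)$ to $(v,j,1,0)$ for every $j$. The leaving step sends $(v,j,\epsilon,z)$ to $(v,j)$ exactly when $z=\epsilon$, and keeps all other vertices.

Entering is safe because $u$ and $v$ have the same neighbours. Leaving is safe because the two predecessors of $(v,j)$ are adjacent.

Extend $x$ to $\hat x$ by zeros on the new layers. A run on $\hat x$ would project to a run of $W$ on $x$, so there is none.

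Now let $C\ni\hat x$ be a subcube of load less than $m$, and fix a set of starting vertices. Call a vertex of $W$ *heavy* if more than $m$ of its copies can be reached, each on some input in $C$. Since $C$ is a product over the layers, heaviness propagates along actions allowed by $C$ and along non-merging steps.

Heaviness also propagates through an absorption. A heavy $v$ stays heavy, using the value 0 in the selection layers. If $u$ is heavy, choose a reachable copy $(u,i)$. In the $i$-th selection layer, more than $m$ of the coordinates $1,\dots,2m$ are free. Setting them to 1 makes $v$ heavy.

By Lemma 11, the projection of $C$ to the original layers blocks neither colour. We conclude:

(∗) If both first vertices are heavy, then both last vertices are heavy.

**Producing a grid.** Define a safe program $Q$. Its single initial vertex is copied to $2m$ pairwise nonadjacent vertices, the *reservoir*. Then repeat the following $2m$ times.

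1. Send reservoir vertex $j$ to copy $j$ of both first vertices of $\widehat W$.
2. Run $\widehat W$.
3. Use the outputs of colour 0 as the new reservoir, and store the outputs of colour 1 as a *row*.

Stored vertices stay put and are adjacent to everything outside their own row. Storing is safe because outputs of different colours are adjacent. At the end, discard the reservoir.

The last layer is the grid $[2m]^2$, with two cells adjacent exactly when they lie in different rows. The *base input* of $Q$ uses $\hat x$ in each repetition and zeros elsewhere. It has no run. By (∗), within any subcube of load less than $m$ containing the base input, more than half of the grid is reachable.

The program $Q$ has a host with $O(m^2)$ vertices. Replace each vertex of $H'$ by $2m$ disjoint copies of the six-vertex graph above, and add the rows.

**The second half.** Let $Q^*$ be $Q$ with all layers complemented and all steps reversed. The definition of a conflict is invariant under this operation, so $Q^*$ is safe. Its runs are the reversed runs of $Q$, on the reversed and negated inputs.

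In the first layer of $Q^*$, distinct cells are adjacent exactly when they lie in the same row. So transposition of the grid is a safe step from the end of $Q$ to the start of $Q^*$. The concatenated program is hosted by the disjoint union of the host of $Q$ and its complement. It gives a UFA with $O(m^2)$ states.

The combined base input is rejected. Every subcube of load less than $m$ that contains it also contains an accepted input. Indeed, more than half of the grid is reachable from the start, more than half can reach the end, and the inputs of the two halves can be chosen independently.

Let $U$ be an $s$-state NFA for the complement. The function $F_U$ is positive at the base input and zero on accepted inputs. So some subcube of load at most $2\log s$ contains the base input and no accepted input. Hence $s\ge2^{m/2}$, which proves Theorem 4. ∎

## 9. Proof of Theorem 5

The vertices of our hosts are tuples of $O(1)$ integers of polynomial size, with $\infty$ coded by an integer. Equality and adjacency to a fixed vertex are decided by comparing these integers with $O(1)$ fixed ones. Thus, for a host with $\nu$ vertices and a fixed pair $(u,v)$, a deterministic automaton with $O(\log\nu)$ states can read the fixed-length binary code of another pair and test whether it equals or conflicts with $(u,v)$.

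Let $\mathcal E$ be the set of pairs used by at least one letter. Encode a letter by listing its pairs:
$$1\langle\text{pair}\rangle\,1\langle\text{pair}\rangle\cdots1\langle\text{pair}\rangle\,0.$$
At the start of a list, the binary automaton in state $u$ guesses $(u,v)\in\mathcal E$. It scans the list deterministically. It moves to $v$ exactly when $(u,v)$ occurs in the list and no listed pair conflicts with it. Invalid codes may be treated in any deterministic way.

Every list, whether or not it encodes a letter, now induces a safe relation, with one path per pair. So the binary automaton is unambiguous. For Theorem 3 we test only conflicts between different colours, which keeps the two languages disjoint.

The construction uses $O(\nu+|\mathcal E|\log\nu)$ states. The original languages are the inverse images of the new ones under the encoding morphism. Taking inverse images preserves unambiguity and does not increase the number of states, so all lower bounds transfer. For Theorem 2, add the three markers afterwards and code the resulting five letters by three bits each.

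It remains to bound $|\mathcal E|$. We use different positions in Lemma 9. Put $s_{i+1}=s_i+2^{\lceil\log n_i\rceil}$, and move the last frame to position $M=2h$. Let $\mathcal I$ consist of all pairs $(p,p+2^j)$ in range. This host has $O(h\log h)$ vertices. The position of any frame but the last depends only on its own mark and on the marks before it.

In Lemma 8, two consecutive layers either lie in the same call, or one of them is a single frame. By induction, consecutive layers share an initial sequence of frames with the same marks, and the step is the identity on these frames. In one of the two layers, only the last frame lies outside this sequence. Actions preserve frames. So each pair in $\mathcal E$ is of one of three kinds:

- one end has position $M$;
- both ends have the same $p$ and the same $q$;
- both ends have the same $p$, and one has $q=\infty$.

For $G_\ell$ this gives $|\mathcal E|=O(\ell\log\ell)$, so the binary automaton has $O(\ell\log^2\ell)$ states.

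For $W_\ell$ there are no marks, and we may take $\mathcal I=\emptyset$. Then $|\mathcal E|=O(\ell)$, and the binary automaton has $O(\ell\log\ell)$ states.

In Section 8, the copied transitions of $W$ contribute $O(m^2)$ pairs. Absorptions occur only in the last frame, which uses $O(1)$ host vertices before copying, so they also contribute $O(m^2)$ pairs. The same bound holds for the reservoir, the rows and the transposition. The binary automaton therefore has $O(m^2\log m)$ states.

Substituting these sizes into the lower bounds $2^{\ell/2}$ and $2^{m/2}$ proves Theorem 5. ∎
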